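# The isometric Whitney embedding theorem with the optimal Hölder exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<\theta<1/2$. We prove that every compact $n$-manifold with a Riemannian metric of class $C^{0,2\theta}$ has infinitely many isometric embeddings into $\mathbb R^{2n}$ of class $C^{1,\theta}$. For $C^1$ metrics this gives every exponent below $1/2$, in every dimension. For $n\ge3$ the previously known thresholds were at most $1/n$, even locally and for smooth metrics. The threshold $1/2$ is optimal for $C^1$ metrics, and the exponent $\theta$ is optimal for $C^{0,2\theta}$ metrics.

## 1. Introduction

Throughout, $M$ is a smooth compact manifold of dimension $n\ge2$, without boundary unless stated otherwise. A $C^1$ map $u:M\to\mathbb R^m$ induces the tensor $u^\sharp e$, given in coordinates by $\nabla u^T\nabla u$. The map is *isometric* for a metric $g$ if $u^\sharp e=g$, and *short* if $u^\sharp e\le g$.

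### Previous results

Cao and Székelyhidi [CS2] proved that if $g\in C^1$, then $(M,g)$ has infinitely many $C^{1,\theta}$ isometric embeddings into $\mathbb R^{2n}$, where
$$\theta<\tfrac13\quad(n=2),\qquad \theta<\tfrac1{n+2}\quad(n\ge3).$$
To our knowledge, the best related results are the following; see also the tables in [IL2].

* **Target $\mathbb R^{2n}$, $n\ge3$.** On Euclidean domains, Zhao [Z] reached $\theta<1/n$ for odd $n$ and $\theta<1/(n+1)$ for even $n$. Inauen's threshold $1/(2n-1)$ in codimension one [I] is smaller. So is the Lewicka–Li threshold $(1+n(n+1)/k)^{-1}$ in codimension $k$ [LL], at $k=n$.
* **Target $\mathbb R^4$, $n=2$.** On a disc, Lewicka [L] reached $\theta<\min\{\beta/2,1\}$ for $C^\beta$ metrics. The preprint [O] announces smooth isometric immersions of closed surfaces with smooth metrics; its statement concerns immersions rather than embeddings.
* **Larger targets.** Källén [Kä] reached $\theta<\beta/2$ for $C^\beta$ metrics, $\beta<2$, in high codimension. Cao and Inauen [CI] reached $\theta<1/2$ for compact manifolds with $C^1$ metrics in $\mathbb R^{n(n+2)}$. Locally, Cao, Hirsch, Inauen and Lewicka [CHIL] (see also [IL2]) reached $\theta<\min\{\beta/2,1\}$ in $\mathbb R^{n(n+1)/2+1}$. This dimension exceeds $2n$ when $n\ge3$.

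### New results

**Theorem 1.** *Let $0<\theta<1/2$ and let $g$ be a Riemannian metric of class $C^{0,2\theta}$ on $M$.*

*(a) There are infinitely many pairwise non-congruent isometric embeddings $(M,g)\to\mathbb R^{2n}$ of class $C^{1,\theta}$. This also holds if $M$ has boundary.*

*(b) If $m\ge2n$, every short immersion $M\to\mathbb R^m$ is a uniform limit of $C^{1,\theta}$ isometric immersions. Every short embedding is a uniform limit of $C^{1,\theta}$ isometric embeddings.*

*In particular, if $g\in C^1$, both statements hold for every $\theta<1/2$.*

We deduce this from a density theorem.

**Theorem 2.** *Let $\theta$ and $g$ be as in Theorem 1, and let $m\ge2n$. Every $C^1$ isometric immersion $(M,g)\to\mathbb R^m$ is a $C^1$-limit of isometric immersions of class $C^{1,\theta}$.*

The exponents cannot be increased, whatever the target dimension. An obstruction of this kind goes back to [Kä]; we include a short proof for completeness.

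**Proposition 3.** *Let $0<\beta\le1$. There is a metric on $M$, of class $C^{0,\beta}$ if $\beta<1$ and of class $C^1$ if $\beta=1$, that has no $C^{1,\theta}$ isometric immersion into any $\mathbb R^m$ with $\theta>\beta/2$.*

The dimension $2n$ in Theorem 1(a) cannot be lowered in general either, since $\mathbb{RP}^n$ does not embed in $\mathbb R^{2n-1}$ when $n$ is a power of two [MS].

Theorem 1 thus gives the optimal threshold under the hypotheses of [CS2]. For $n\ge3$ it is new even for smooth metrics on a ball. For $n=2$ it raises the threshold for embeddings of closed surfaces from $1/3$ to $1/2$. For $C^{0,\beta}$ metrics with $\beta<1$ it attains the endpoint $\theta=\beta/2$, which the results above for such metrics exclude in every codimension. We make no claim about $\theta=1/2$, or about larger exponents for smoother metrics.

### Method

Let $\tau$ be small. Up to an error $O(\tau^2)$, a tensor $I+\tau H$ with $|H|\le 1/n$ is a positive combination of the squares of the covectors $e_i\pm\tau e_a$. For fixed $i$ these covectors are nearly parallel. The main new observation is that the corresponding corrugations can share one normal vector and have comparable frequencies. After a tangential correction, their interaction is only $O(\tau^2)$.

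Hence $n$ normal vectors correct all $n(n+1)/2$ components of the metric in a single step. The defect decreases by a factor of almost $\tau$, while the frequency increases by little more than $1/\tau$. This gives the exponent $1/2$.

The second new ingredient is a partition of unity that moves during the iteration. It replaces the induction over skeleta in [CS1, CS2] and loses nothing in the exponent.

The general scheme is that of Nash and Kuiper [N, Ku], in the quantitative form of [CDS]. Removing oscillatory errors by repeated integration by parts is due to Cao, Hirsch and Inauen [CHI]. Tying each normal direction to a fixed direction of oscillation, and propagating anisotropic estimates, is an idea from [IL1, L, CHIL]. As in [CS2], we build each perturbation on a mollified map and add it to the unmollified one.

We use two classical theorems.

* **Whitney [W].** $M$ embeds smoothly in $\mathbb R^{2n}$.
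* **Nash–Kuiper [N, Ku]; see also [DL].** If $g$ is continuous and $m\ge n+1$, every short immersion (embedding) $M\to\mathbb R^m$ is a uniform limit of $C^1$ isometric immersions (embeddings).

## 2. The local step

We use operator norms for matrices and for higher derivatives. Let $m\ge2n$, and let $E$ be the $m\times n$ matrix of the standard inclusion $\mathbb R^n\subset\mathbb R^m$. The components of a map $u$ are $u^1,\dots,u^m$. Fix an integer $J\ge2$. In this section, $C$ depends only on $n,m,J$, and $C_k$ may also depend on $k$.

Fix a kernel $\phi\in C_c^\infty(B_1)$ with integral $1$ whose moments of orders $1,\dots,J-1$ vanish. Given a scale $\ell$, write $\bar f=f*\phi_\ell$, where $\phi_\ell=\ell^{-n}\phi(\cdot/\ell)$. Then
$$
|\nabla^k\bar f(x)|\le C_k\ell^{-k}\sup_{B_\ell(x)}|f|,\qquad
|f(x)-\bar f(x)|\le C\ell^J\sup_{B_\ell(x)}|\nabla^Jf|. \tag{2.1}
$$
The second bound follows from Taylor's formula. Put $\gamma=(n\|\phi\|_{L^1})^{-1}$. Given $\tau\in(0,1)$, define for $1\le i,a\le n$
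$$\omega^i_a=1\ \text{ if }a=i,\qquad \omega^i_a=\tau\ \text{ if }a\ne i.$$
Note that $\omega^i_a\omega^i_b\ge\tau^2$ for all $i,a,b$.

**Lemma 4.** *There is $\tau_0=\tau_0(n,m,J)\in(0,1)$ with the following property. Let*
$$0<\tau\le\tau_0,\qquad 0<\varepsilon\le\tau^3,\qquad\lambda>0,\qquad \ell=(\tau\lambda)^{-1}.$$
*Let $\chi\in C_c^\infty(\mathbb R^n)$, and let $\Omega$ be an open set containing the $2\ell$-neighbourhood of $\operatorname{supp}\chi$. Let $u:\Omega\to\mathbb R^m$ be smooth, and let $H$ be a continuous field of symmetric $n\times n$ matrices on $\Omega$. Assume that on $\Omega$:*

* **(A1)** $|H|\le\gamma$, *and* $|\nabla^k\chi|\le\ell^{-k}$ *for* $0\le k\le J+5$;
* **(A2)** $|\nabla u-E|\le\tau^2$;
* **(A3)** $|\nabla^{k+1}u|\le\varepsilon\lambda^k$ *for* $1\le k\le J$, *and moreover* $|\nabla^{J+1}u|\le\tau^{J+2}\varepsilon\lambda^J$;
* **(A4)** $|\partial_a\partial_bu^{n+i}|\le\varepsilon\lambda\,\omega^i_a\omega^i_b$ *for* $1\le i,a,b\le n$.

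*Then there is a smooth map $p:\mathbb R^n\to\mathbb R^m$, supported in $\operatorname{supp}\chi$, such that $p$ and $G=(u+p)^\sharp e-u^\sharp e$ satisfy:*

* **(B1)** $|G-\varepsilon^2\chi^2(I+\tau\bar H)|\le C\varepsilon^2\tau^2$;
* **(B2)** $|\nabla^kp|\le C\varepsilon\lambda^{k-1}$ *for* $0\le k\le J+1$;
* **(B3)** $|\nabla^kG|\le C\varepsilon^2\lambda^k$ *for* $0\le k\le J$;
* **(B4)** $|\partial_a\partial_bp^{n+i}|\le C\varepsilon\lambda\,\omega^i_a\omega^i_b$ *for* $1\le i,a,b\le n$.

**Proof.** Replacing $u,\chi,H$ by $\ell^{-1}u(\ell\,\cdot)$, $\chi(\ell\,\cdot)$, $H(\ell\,\cdot)$, we may assume that $\ell=1$ and $\lambda=1/\tau$. We work on the open $1$-neighbourhood $\Omega'$ of $\operatorname{supp}\chi$.

*Step 1: frames.* By (2.1), (A2) and (A3),
$$
|\nabla\bar u-E|\le C\tau^2,\qquad |\nabla^{k+1}\bar u|\le C_k\frac\varepsilon\tau\quad(k\ge1),\qquad |\nabla u-\nabla\bar u|\le C\varepsilon\tau^2. \tag{2.2}
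$$
Set $F=\nabla\bar u\,(\nabla\bar u^T\nabla\bar u)^{-1}$, so that $\nabla\bar u^TF=I$. Project $e_{n+1},\dots,e_{2n}$ orthogonally onto the normal space of $\bar u$ and apply the Gram–Schmidt process. This gives orthonormal normal fields $\nu_1,\dots,\nu_n$.

If $\tau_0$ is small, $F$ and $\nu_i$ are fixed smooth functions of the matrix $\nabla\bar u$ in a neighbourhood of $E$. Hence
$$
|F|\le C,\qquad|\nu_i-e_{n+i}|\le C\tau^2,\qquad |\nabla^kF|+|\nabla^k\nu_i|\le C_k\frac\varepsilon\tau\le C_k\tau^2\quad(k\ge1). \tag{2.3}
$$
The second fundamental form of $\bar u$ in the direction $\nu_i$ is
$$L^i_{ab}=\nu_i\cdot\partial_a\partial_b\bar u=\partial_a\partial_b\bar u^{\,n+i}+(\nu_i-e_{n+i})\cdot\partial_a\partial_b\bar u .$$
Apply (A4) and (2.1) to the first term, and (2.2) and (2.3) to the second. This gives
$$
|\nabla^kL^i_{ab}|\le C_k\frac\varepsilon\tau\,\omega^i_a\omega^i_b\qquad(k\ge0). \tag{2.4}
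$$

*Step 2: the displacement along $\nu_i$.* In Steps 2 and 3 we fix $i$ and write $\omega_a=\omega^i_a$.

A *profile* is a smooth function $f(x,t)$ on $\Omega'\times(\mathbb R/2\pi\mathbb Z)$. We write $\|f\|_k$ for its $C^k$ norm in $(x,t)$, and $\langle f\rangle$ for its mean in $t$. Put
$$D_i=\partial_{x_i}+\tau^{-1}\partial_t,\qquad D_a=\partial_{x_a}\quad(a\ne i).$$
Then
$$
\partial_a\big[f(x,x_i/\tau)\big]=(D_af)(x,x_i/\tau),\qquad \|D_af\|_{k-1}\le C_k\tau^{-1}\omega_a\|f\|_k. \tag{2.5}
$$

Let $\xi_1,\dots,\xi_{2n}$ be the vectors $\pm e_1,\dots,\pm e_n$ of $\mathbb R^n$, and set
$$c_h=\Big(\frac1{2n}+\frac14\,\xi_h\cdot\bar He_i\Big)^{1/2},\qquad h=1,\dots,2n.$$
Since $|\bar H|\le1/n$, we have $c_h^2\ge1/(4n)$. So $|\nabla^kc_h|\le C_k$ by (2.1). From $\sum_h\xi_h=0$ and $\sum_h\xi_h\otimes\xi_h=2I$ we get
$$
\sum_hc_h^2=1,\qquad\sum_hc_h^2\,\xi_h=\tfrac12\bar He_i. \tag{2.6}
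$$
Define
$$V(x,t)=\sqrt2\,\varepsilon\tau\,\chi(x)\sum_{h=1}^{2n}\frac{c_h(x)}h\sin\vartheta_h,\qquad \vartheta_h=h\,(t+\xi_h\cdot x).$$
Then $\langle V\rangle=0$ and $\|V\|_{J+5}\le C\varepsilon\tau$. The vector $DV=(D_1V,\dots,D_nV)$ is
$$DV=\sqrt2\,\varepsilon\sum_h\Big(\chi c_h\cos\vartheta_h\,(e_i+\tau\xi_h)+\frac\tau h\sin\vartheta_h\,\nabla(\chi c_h)\Big).$$
For each $x$, the $4n$ functions $\sqrt2\cos\vartheta_h$ and $\sqrt2\sin\vartheta_h$ are orthonormal with respect to the mean in $t$. By (2.6),
$$
\begin{aligned}
\langle DV\otimes DV\rangle&=\varepsilon^2\chi^2\sum_hc_h^2\,(e_i+\tau\xi_h)\otimes(e_i+\tau\xi_h)+O(\varepsilon^2\tau^2)\\
&=\varepsilon^2\chi^2\Big(e_i\otimes e_i+\frac\tau2\big(e_i\otimes\bar He_i+\bar He_i\otimes e_i\big)\Big)+O(\varepsilon^2\tau^2).
\end{aligned} \tag{2.7}
$$

*Step 3: the tangential correction.* Let
$$S=DV\otimes DV-\langle DV\otimes DV\rangle-2VL^i.$$
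Since $L^i$ does not depend on $t$, we have $\langle S\rangle=0$. By (2.4) and (2.5),
$$
\|S_{ab}\|_{J+4}\le C\varepsilon^2\omega_a\omega_b. \tag{2.8}
$$
Thus only the $i$-th row and column of $S$ need to be cancelled.

For a profile $f$ of mean zero, let $\partial_t^{-1}f$ be its primitive in $t$ of mean zero, and put
$$Qf=\tau\,\partial_t^{-1}f-\tau^2\,\partial_{x_i}\partial_t^{-2}f.$$
Then $Qf$ has mean zero, and
$$
\|Qf\|_{k-1}\le C_k\tau\|f\|_k,\qquad f-D_iQf=\tau^2\,\partial_{x_i}^2\partial_t^{-2}f. \tag{2.9}
$$
Define $W=(W_1,\dots,W_n)$ by
$$W_i=-\tfrac12QS_{ii},\qquad W_a=-Q\big(S_{ia}+\partial_{x_a}W_i\big)\quad(a\ne i).$$
By (2.8) and (2.9), for $a\neq i$,
$$
\|W_i\|_{J+3}\le C\varepsilon^2\tau,\qquad \|S_{ia}+\partial_{x_a}W_i\|_{J+2}\le C\varepsilon^2\tau,\qquad\|W_a\|_{J+1}\le C\varepsilon^2\tau^2. \tag{2.10}
$$
We claim that
$$
|S_{ab}+D_aW_b+D_bW_a|\le C\varepsilon^2\tau^2\qquad\text{for all }a,b. \tag{2.11}
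$$
For $a=b=i$, the expression equals $f-D_iQf$ with $f=S_{ii}$. For $b=i\ne a$, it equals $f-D_iQf$ with $f=S_{ia}+\partial_{x_a}W_i$. In both cases (2.9) gives the bound. For $a,b\ne i$, each of the three terms is $O(\varepsilon^2\tau^2)$ by (2.8) and (2.10). This proves (2.11).

*Step 4: the perturbation.* For each $i$, take the profiles just constructed and set
$$v_i(x)=V(x,x_i/\tau),\qquad w^{(i)}(x)=W(x,x_i/\tau).$$
Let $w=\sum_iw^{(i)}$. All these functions vanish outside $\operatorname{supp}\chi$. Summing (2.7) and (2.11) over $i$, and using the symmetry of $\bar H$, we obtain
$$
\sum_i\big(\nabla v_i\otimes\nabla v_i-2v_iL^i\big)+\nabla w+\nabla w^T=\varepsilon^2\chi^2(I+\tau\bar H)+O(\varepsilon^2\tau^2). \tag{2.12}
$$
Define
$$p=\sum_{i=1}^nv_i\nu_i+Fw,$$
extended by zero outside $\Omega'$.

Write $f=O_*(s)$ if $|\nabla^kf|\le Cs\tau^{-k}$ for $0\le k\le J$. By the Leibniz rule, $O_*(s)\,O_*(s')=O_*(ss')$. The preceding estimates and (A3) give
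$$
\begin{gathered}
v_i=O_*(\varepsilon\tau),\qquad\nabla v_i=O_*(\varepsilon),\qquad w=O_*(\varepsilon^2\tau),\qquad\nabla w=O_*(\varepsilon^2),\\
F,\ \nu_i=O_*(1),\qquad \nabla F,\ \nabla\nu_i,\ \nabla^2\bar u,\ L^i=O_*(\varepsilon/\tau),\qquad\nabla(u-\bar u)=O_*(\varepsilon).
\end{gathered}
$$
Therefore $|p|\le C\varepsilon\tau$ and
$$
\partial_ap=\sum_i(\partial_av_i)\,\nu_i+O_*(\varepsilon^2)=O_*(\varepsilon). \tag{2.13}
$$
This proves (B2).

Differentiating (2.13) and using (2.3), we get
$$\partial_a\partial_bp^{n+i}=\partial_a\partial_bv_i+O(\varepsilon\tau)+O(\varepsilon^2/\tau).$$
By (2.5), the first term is at most $C(\varepsilon/\tau)\,\omega^i_a\omega^i_b$. The other two are $O((\varepsilon/\tau)\tau^2)$. This proves (B4).

Finally, $\partial_a\bar u\cdot p=w_a$. Differentiating this identity gives
$$\partial_a\bar u\cdot\partial_bp=\partial_bw_a-\sum_iv_iL^i_{ab}-\partial_a\partial_b\bar u\cdot Fw,$$
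where the last term is $O_*(\varepsilon^3)$. Together with (2.13), this yields
$$
\begin{aligned}
G_{ab}={}&\sum_i\big(\partial_av_i\,\partial_bv_i-2v_iL^i_{ab}\big)+\partial_aw_b+\partial_bw_a\\
&+\partial_a(u-\bar u)\cdot\partial_bp+\partial_b(u-\bar u)\cdot\partial_ap+O_*(\varepsilon^3).
\end{aligned}
$$
Every term is $O_*(\varepsilon^2)$, which proves (B3). By (2.2) and $\varepsilon\le\tau^3$, the second line is bounded by $C\varepsilon^2\tau^2$. So (B1) follows from (2.12). ∎

## 3. Charts and a moving partition of unity

**Lemma 5.** *Let $g$ be continuous, let $f:(M,g)\to\mathbb R^m$ be a $C^1$ isometric immersion, and let $\rho>0$. There are $r>0$, smooth charts $\Phi_j:B_{3r}\to M$ and matrices $O_j\in O(m)$, $1\le j\le P$, such that:*

1. *the sets $\Phi_j(B_r)$ cover $M$;*
2. *each point lies in at most $2\cdot5^n$ of the sets $\Phi_j(B_{2r})$;*
3. *$|\Phi_j^*g-I|\le\rho$ and $|O_j\nabla(f\circ\Phi_j)-E|\le\rho$ on $B_{3r}$.*

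**Proof.** Choose a smooth metric $g'$ uniformly close to $g$. For small $r$, choose a maximal set of points with mutual $g'$-distances at least $r$. Let $\Phi_j$ be $g'$-normal coordinates at these points. Maximality gives property 1.

The balls of radius $r/2$ about the chosen points are disjoint. Those whose centres are within $2r$ of a given point lie in a ball of radius $5r/2$. Comparing volumes gives property 2 for small $r$.

As $r\to0$, both $|\Phi_j^*g'-I|$ and the oscillation of $\nabla(f\circ\Phi_j)$ on $B_{3r}$ tend to zero, uniformly in $j$. Also, the columns of $\nabla(f\circ\Phi_j)(0)$ are as close to orthonormal as we wish if $g'$ is close enough to $g$. This gives property 3. ∎

Given such charts, put $r_k=r\big(1+\frac1{k+2}\big)$ for $k\ge-1$. These radii decrease from $2r$ towards $r$. For $q\ge0$, choose smooth functions $\alpha_{q,j}:M\to[0,\pi/2]$ with
$$\alpha_{q,j}=\pi/2\ \text{ on }\Phi_j(B_{r_{2q+1}}),\qquad\alpha_{q,j}=0\ \text{ outside }\Phi_j(B_{r_{2q}}).$$
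We obtain them by rescaling one fixed cutoff function in the radial variable. Define
$$\chi_{q,j}=\sin\alpha_{q,j}\prod_{j'<j}\cos\alpha_{q,j'},\qquad\Omega_{q,j}=\Phi_j(B_{r_{2q-1}}).$$

These functions have three properties. First, by telescoping and property 1,
$$
\sum_j\chi_{q,j}^2=1-\prod_j\cos^2\alpha_{q,j}=1. \tag{3.1}
$$
Second, in the $j$-th chart,
$$
|\nabla^k\chi_{q,j}|\le K(q+1)^{2k}\quad(1\le k\le J+5),\qquad \operatorname{dist}(\operatorname{supp}\chi_{q,j},\partial\Omega_{q,j})\ge\frac1{K(q+1)^2}, \tag{3.2}
$$
where $K$ depends only on the charts and on $J$. Third,
$$
\operatorname{supp}\chi_{s,j'}\cap\Omega_{q,j}=\emptyset\qquad\text{if }s<q\text{ and }j'>j. \tag{3.3}
$$
Indeed, $\chi_{s,j'}$ contains the factor $\cos\alpha_{s,j}$. This factor vanishes on the open set $\Phi_j(B_{r_{2s+1}})$, which contains $\Omega_{q,j}$.

We will use much higher frequencies in charts with higher index. By (3.3), a step in one chart never meets an earlier perturbation from a chart with higher index.

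## 4. Proof of Theorem 2

Let $f$ be a $C^1$ isometric immersion. We use the norm $\|u\|_{C^1}=\sup|u|+\sup|du|_g$.

### 4.1. Parameters

Put $\sigma=\theta+\frac12$, so that $2\theta<\sigma<1$. Fix an integer $J\geq 2$ with $J-1\ge\sigma(J+2)$. For a large number $R$, with $R^\theta\ge2$, define
$$\tau=R^{-\sigma},\qquad\varepsilon_q=\tau^3R^{-\theta q},\qquad\delta_q=\sum_{s\ge q}\varepsilon_s^2.$$
Then $\delta_0\le2\tau^6$, and the choice of $J$ gives
$$
R^{1-J}\le\tau^{J+2}. \tag{4.1}
$$

Apply Section 3 with $\rho=\tau^3$. "In chart $j$" will mean that we use the coordinates $\Phi_j$ on $M$ and rotate the target by $O_j$. In each chart, the coordinate norm of a differential or of a 2-tensor is within a factor $2$ of its $g$-norm.

The map $\sqrt{1-\delta_0}\,f$ induces the metric $(1-\delta_0)g$. For large $R$ it is within $\tau^3/2$ of $f$ in $C^1$. Approximating it in $C^1$, we find a smooth map $u_0$ with
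$$
\|u_0-f\|_{C^1}\le\tau^3,\qquad|(1-\delta_0)g-u_0^\sharp e|_g\le\tfrac\gamma4\tau\varepsilon_0^2. \tag{4.2}
$$
Finally, for a large number $A\ge1$, set
$$\lambda_{q,j}=A^jR^q,\qquad\ell_{q,j}=(\tau\lambda_{q,j})^{-1}\qquad(q\ge0,\ 1\le j\le P).$$

**Convention on constants.** Constants $C$ depend only on $n,m,\theta$. Constants $K$ may also depend on $g$, $f$, $R$, the charts and $u_0$, but not on $A$ or $q$. We choose $R$ first, then the charts and $u_0$, and $A$ last. There are finitely many largeness conditions on $R$ and on $A$, and none depends on $q$.

### 4.2. The induction

We construct smooth maps $u_q$ with
$$
|(1-\delta_q)g-u_q^\sharp e|_g\le\tfrac\gamma4\tau\varepsilon_q^2. \tag{4.3}
$$
For $q=0$ this is part of (4.2). Given $u_q$, set
$$T_q=(1-\delta_{q+1})g-u_q^\sharp e.$$
For $j=1,\dots,P$ in turn, we apply Lemma 4 in chart $j$, with
$$\varepsilon=\varepsilon_q,\quad\lambda=\lambda_{q,j},\quad\chi=\chi_{q,j},\quad\Omega=\Omega_{q,j},\quad u=u_q+\sum_{j'<j}p_{q,j'},$$
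and with $H$ defined by $T_q=\varepsilon^2(I+\tau H)$. We call the resulting perturbation $p_{q,j}$ and the resulting metric increment $G_{q,j}$. Both extend by zero to $M$. We then set $u_{q+1}=u_q+\sum_jp_{q,j}$, so that
$$u_{q+1}^\sharp e=u_q^\sharp e+\sum_jG_{q,j}.$$

We now verify the hypotheses of Lemma 4 at step $(q,j)$. We may assume (4.3) for $q$, and the conclusions of the lemma at all earlier steps. We have $\varepsilon\le\tau^3$, and $\tau\le\tau_0$ for large $R$.

*Verification of (A1).* Since $\delta_q-\delta_{q+1}=\varepsilon_q^2$, (4.3) and Lemma 5 give $|H|\le\tau^2+\gamma/2\le\gamma$ for large $R$.

We have $|\chi|\le1$ and $\ell_{q,j}^{-1}\ge\tau AR^q$. By (3.2), if $A$ is large, then for all $q$ the required bounds on $\nabla^k\chi$ hold and $\Omega$ contains the $2\ell$-neighbourhood of $\operatorname{supp}\chi$.

*Verification of (A2).* At each level $s$, a given point lies in the supports of at most $2\cdot5^n$ of the perturbations. By (B2) and (4.2),
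$$
\|u-f\|_{C^1}\le\tau^3+C\sum_{s\ge0}\varepsilon_s\le C\tau^3. \tag{4.4}
$$
Hence $|\nabla u-E|\le C\tau^3\le\tau^2$ in chart $j$, for large $R$.

*Verification of (A3) and (A4).* By (3.3), on $\Omega$ we have $u=u'+u''$, where
$$u'=u_0+\sum_{j'<j}\sum_{s\le q}p_{s,j'},\qquad u''=\sum_{s<q}p_{s,j}.$$
A change of chart preserves (B2) for derivatives of positive order, and preserves (B3), with $C$ replaced by $K$. This holds because all frequencies are at least $1$. Thus, for $1\le k\le J$,
$$
|\nabla^{k+1}u'|\le K+K\sum_{j'<j}\sum_{s\le q}\varepsilon_s\lambda_{s,j'}^k\le\frac KA\,\varepsilon\lambda^k\le\frac12\tau^{J+2}\varepsilon\lambda^k \tag{4.5}
$$
for large $A$. Here we summed a geometric series in $s$, and used $\lambda_{q,j'}\le\lambda/A$ and $\varepsilon\lambda^k\ge\varepsilon_0A$.

The terms of $u''$ were all constructed in chart $j$. So (B2) and (B4) apply to them with their original constants, and summing over $s<q$ gives
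$$
|\nabla^{k+1}u''|\le CR^{\theta-k}\varepsilon\lambda^k\quad(1\le k\le J),\qquad
|\partial_a\partial_b(u'')^{n+i}|\le CR^{\theta-1}\varepsilon\lambda\,\omega^i_a\omega^i_b. \tag{4.6}
$$
Take $R$ so large that $CR^{\theta-1}\le\frac12$. Then (4.1) also gives $CR^{\theta-J}\le\frac12\tau^{J+2}$. Adding (4.5) and (4.6) proves (A3). It also proves (A4), since $\tau^{J+2}\le\omega^i_a\omega^i_b$.

Lemma 4 therefore applies at every step of level $q$.

*Proof of (4.3) for $q+1$.* We first estimate the mollification error $T_q-\bar T_q$ on $\operatorname{supp}\chi_{q,j}$, in chart $j$ and at scale $\ell=\ell_{q,j}$. Since $g\in C^{0,2\theta}$,
$$
|g-\bar g|\le K\ell^{2\theta}\le KA^{-2\theta}\varepsilon_q^2\le\tau^2\varepsilon_q^2 \tag{4.7}
$$
for large $A$. This is the only use of the Hölder continuity of $g$.

By (3.3), on $\Omega_{q,j}$ we have
$$u_q^\sharp e=u_0^\sharp e+\sum_{j'<j}\sum_{s<q}G_{s,j'}+\sum_{s<q}G_{s,j}.$$
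Use (B3) and sum as in (4.5) and (4.6). By (4.1) and $2\theta<1$, for large $A$,
$$|\nabla^J(u_q^\sharp e)|\le\Big(\frac KA+CR^{2\theta-J}\Big)\varepsilon_q^2\lambda_{q,j}^J\le C\tau^{J+2}\varepsilon_q^2\lambda_{q,j}^J=C\tau^2\varepsilon_q^2\,\ell^{-J}.$$
With (2.1) and (4.7), this gives $|T_q-\bar T_q|\le C\tau^2\varepsilon_q^2$ on $\operatorname{supp}\chi_{q,j}$.

Since $\bar T_q=\varepsilon_q^2(I+\tau\bar H)$, estimate (B1) now yields
$$|\chi_{q,j}^2T_q-G_{q,j}|_g\le C\tau^2\varepsilon_q^2 .$$
The left side vanishes outside $\Phi_j(B_{2r})$. By (3.1) and the bounded overlap of these sets,
$$
|(1-\delta_{q+1})g-u_{q+1}^\sharp e|_g=\Big|\sum_j\big(\chi_{q,j}^2T_q-G_{q,j}\big)\Big|_g\le C\tau^2\varepsilon_q^2=CR^{2\theta-\sigma}\,\tau\varepsilon_{q+1}^2.
$$
Here $C$ does not depend on $R$, and $\sigma>2\theta$. So $CR^{2\theta-\sigma}\le\gamma/4$ for large $R$. This closes the induction.

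### 4.3. Convergence

All parameters are now fixed. Let $K'$ denote constants that may depend on all of them, but not on $q$. By (B2), in each chart, on $B_{2r}$,
$$|u_{q+1}-u_q|+|\nabla(u_{q+1}-u_q)|\le K'R^{-\theta q},\qquad|\nabla^2(u_{q+1}-u_q)|\le K'R^{(1-\theta)q}.$$
So $u_q$ converges in $C^1$ to a map $u_\infty$. By (4.3), $u_\infty^\sharp e=g$.

For $x,y\in B_{2r}$ with $0<d=|x-y|\le1$,
$$|\nabla u_\infty(x)-\nabla u_\infty(y)|\le K'd+K'\sum_{q:\,R^qd\le1}d\,R^{(1-\theta)q}+K'\sum_{q:\,R^qd>1}R^{-\theta q}\le K'd^{\,\theta}.$$
Hence $u_\infty\in C^{1,\theta}$.

Finally, (4.4) gives $\|u_\infty-f\|_{C^1}\le CR^{-3\sigma}$. Since $R$ can be taken arbitrarily large, Theorem 2 follows. ∎

## 5. Proof of Theorem 1

(b) By the Nash–Kuiper theorem, a short immersion (embedding) is a uniform limit of $C^1$ isometric immersions (embeddings). Apply Theorem 2 to these maps. Embeddings of a compact manifold form an open set in the $C^1$ topology, so the approximations of an embedding can be taken to be embeddings.

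(a) Let $f_0:M\to\mathbb R^{2n}$ be a Whitney embedding. For all small $t>0$, the map $tf_0$ is a short embedding. By (b), there are $C^{1,\theta}$ isometric embeddings whose images have arbitrarily small positive diameter. Infinitely many of them are therefore pairwise non-congruent.

If $M$ has boundary, extend $g$ to a $C^{0,2\theta}$ metric on the double of $M$. Apply the result to the double and restrict the embeddings to $M$. ∎

## 6. Proof of Proposition 3

For $s$ near $0$, put $\mu(s)=|s|^\beta$ if $\beta<1$. If $\beta=1$, put $\mu(s)=|s|/\log(1/|s|)$ and $\mu(0)=0$; this function is $C^1$. Choose a metric of the required class which, near the origin of some chart, equals
$$g=I+\mu(x_1)\,e_2\otimes e_2.$$

Suppose that $u\in C^{1,\theta}$ is isometric. Set $z(x)=u(x)-\nabla u(0)x$ and $w=\nabla u(0)^Tz$. Since $g(0)=I$,
$$\mu(x_1)\,e_2\otimes e_2=\nabla w+\nabla w^T+\nabla z^T\nabla z=\nabla w+\nabla w^T+O(|x|^{2\theta}).$$
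We restrict this identity to the $(x_1,x_2)$-plane and take its upper left $2\times2$ block.

Choose $\psi\in C_c^\infty((-1,1)^2)$ with $\int|y_1|^\beta\,\partial_1^2\psi\,dy\ne0$. This is possible because $|y_1|^\beta$ is not affine in $y_1$. For small $s>0$, integrate the identity against the matrix field
$$\begin{pmatrix}\partial_2^2\psi&-\partial_1\partial_2\psi\\-\partial_1\partial_2\psi&\partial_1^2\psi\end{pmatrix}(x/s).$$
This field is symmetric and divergence-free, so the terms containing $w$ integrate to zero. We obtain
$$\int\mu(sy_1)\,\partial_1^2\psi(y)\,dy=O(s^{2\theta}).$$
As $s\to0$, the quotient $\mu(sy_1)/\mu(s)$ converges boundedly to $|y_1|^\beta$ on $|y_1|\le1$. Hence $\mu(s)=O(s^{2\theta})$, which forces $2\theta\le\beta$. ∎
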